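\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\usepackage[left=2.5cm,right=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}
\title[Almost everywhere smoothness of viscoelastic flows]{Almost everywhere smoothness for the corotational Oldroyd system and related viscoelastic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

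\begin{abstract}
We study incompressible viscoelastic flows without stress diffusion on the torus of dimension two or three, assuming that the elastic stress grows at most linearly with the strain accumulated by a particle. This covers the corotational Oldroyd model of Lions and Masmoudi, the Doi model for rigid rods and a class of integral models. For smooth data of any size we construct global suitable weak solutions, and we show that each of them is smooth in space outside a closed set which has measure zero at every time.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $d\in\{2,3\}$. The velocity $u$ and the pressure $p$ of an incompressible viscoelastic fluid in $\T^d=\R^d/\mathbb Z^d$ obey
\begin{equation}\label{eq:NS}
\begin{cases}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=\dv\sigma\\
\dv u=0\,,
\end{cases}
\end{equation}
where the matrix $\sigma$ is the elastic stress. The system is closed by a constitutive law. Our main example is the corotational Oldroyd law
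\begin{equation}\label{eq:Old}
\partial_t\sigma+u\cdot\nabla\sigma+\sigma W-W\sigma+\kappa\sigma=\beta D\,,
\end{equation}
in which $D$ and $W$ are the symmetric and antisymmetric parts of $\nabla u$, $\kappa\ge0$ and $\beta\in\R$. Throughout the paper the initial data
\begin{equation}\label{eq:data}
u(\cdot,0)=u_0\,,\qquad\sigma(\cdot,0)=\sigma_0
\end{equation}
are smooth, with $\dv u_0=0$, and are not assumed to be small.

\subsection{Main result}
Lions and Masmoudi \cite{LM} proved that \eqref{eq:NS}--\eqref{eq:data} has global weak solutions. We show that the singularities of the system, if there are any, stay in a closed null set for all time.

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$. There exist a global weak solution of \eqref{eq:NS}--\eqref{eq:data}, with
\begin{equation}\label{eq:class}
u\in L^\infty((0,T),L^2)\cap L^2((0,T),H^1)\,,\qquad\sigma\in L^\infty((0,T),L^2)\qquad\text{for all }T>0\,,
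\end{equation}
and a closed set $\Sing\subset\T^d\times[0,\infty)$ such that
\begin{itemize}
\item all space derivatives of $u$ and $\sigma$ are locally bounded outside $\Sing$,
\item for every $t\ge0$ the set $\{x:(x,t)\in\Sing\}$ has Lebesgue measure zero,
\item the path of almost every particle never meets $\Sing$.
\end{itemize}
If $d=2$, every weak solution in the class \eqref{eq:class} has these properties. If $d=3$, so does every weak solution in this class which satisfies the local energy inequality \eqref{eq:LEI}.
\end{theorem}

We use only two features of \eqref{eq:Old}. The stress of a particle depends smoothly on the velocity gradients it has experienced, and it is bounded by a multiple of $1+\int_0^t|\nabla u|\,ds$, the integral being taken along its path. We call such laws \emph{admissible} (Definition \ref{def:law}). They include the Doi model for dilute rigid rods and integral laws of K-BKZ type with bounded or logarithmic strain measure.

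\begin{theorem}\label{thm:general}
Let $d\in\{2,3\}$. For every admissible law, \eqref{eq:NS} has a global suitable weak solution with initial velocity $u_0$ (Definition \ref{def:sws}), and every suitable weak solution has the three properties listed in Theorem \ref{thm:main}.
\end{theorem}

Smooth solutions of Oldroyd systems exist for a short time \cite{GS} and can be continued while the stress satisfies suitable $L^\infty$ bounds \cite{ChM}. Such bounds are not available even for $d=2$, because $\nabla u$ depends on $\sigma$ through a singular integral. Global weak solutions have been constructed for several other models \cite{LM2,Ma}. When the stress is bounded a priori, global smoothness is known in two dimensions, by Constantin and Masmoudi \cite{CoM} for rods and by Chupin \cite{Ch} for integral laws; it is also known for rods in a three-dimensional Stokes flow \cite{OT}. With inertia, the three-dimensional models contain the Navier--Stokes equations, for which one has the partial regularity theorem of Caffarelli, Kohn and Nirenberg \cite{CKN}. Hynd \cite{Hy} extended that theorem to a viscoelastic system with diffusion in the elastic variable. For the models treated here, which have no such diffusion, we know of no earlier theorem giving smoothness almost everywhere when $d=3$, nor for \eqref{eq:Old} with $\beta\neq0$ when $d=2$.

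\subsection{An $\eps$-regularity theorem}
Since \eqref{eq:Old} does not smooth the stress, a particle which has met a singularity may carry it forever, and a Sobolev flow could spread such particles densely. A regularity criterion must therefore involve the whole past of a particle, and not a small parabolic cylinder. We write $[f]_B$ for the average of $f$ on a ball $B$.

\begin{theorem}\label{thm:ereg}
Let $d=3$. Given an admissible law and $T,N>0$, there is $\eps>0$ with the following property. Let $(u,\sigma)$ be a suitable weak solution and let $\gamma:[0,T]\to\T^3$ solve $\dot\gamma=u(\gamma,t)$. Assume that $u\in L^{24}$ and $\sigma\in L^{12}$ near the graph of $\gamma$, and that for all sufficiently small $r$
\begin{equation}\label{eq:small}
\int_0^T\big|[\nabla u(t)]_{B_r(\gamma(t))}\big|\,dt\le N\,,\qquad
\int_0^T\fint_{B_r(\gamma(t))}\big|\sigma-[\sigma(t)]_{B_r(\gamma(t))}\big|^4\,dx\,dt\le\eps^4\,.
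\end{equation}
Then all space derivatives of $u$ and $\sigma$ are bounded near $(\gamma(t),t)$, for every $t\in[0,T)$.
\end{theorem}

To prove this theorem, and to verify its hypotheses on almost every path, we use three ingredients.
\begin{itemize}
\item We measure the excess on balls which move with the fluid, and account for non-local effects by a weighted contribution of the larger scales. An excess of this kind is used by Colombo and Haffter \cite{CH} for the SQG equation; see also \cite{CV} for the moving frame. Here no diffusion makes the excess of $\sigma$ decay from one scale to the next. Instead, the excess at one scale is controlled by \emph{time integrals} of the excess at larger scales, and we apply Gr\"onwall's lemma to all scales together.
\item Rough material must be kept away from the path. As a heuristic, a lump of stress of size $S$ and diameter $r$ induces velocities of order $Sr$, so lumps which are small only in $L^q$ with $q<3$ may move arbitrarily fast. We prove the endpoint bound $\nabla u\in L^1_tL^{3,1}_x$. By a theorem of Stein \cite{St}, this Lorentz norm controls the velocity of \emph{all} particles near a typical one. One-sided bounds of this type were used to prove uniqueness of trajectories in \cite{CC,BCD}, and in \cite{Ga} for the Navier--Stokes equations.
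\item From that control we build a cut-off function which decreases along every path. It localizes the constitutive law with no error term, and raises the integrability of $\sigma$ from $L^3$ to $L^{12}$ near almost every path.
\end{itemize}

\subsection{Questions left open}
We obtain no bound on the Hausdorff dimension of $\Sing$, and we do not decide whether it can be non-empty. The upper-convected Oldroyd-B law is not admissible, since its stress can grow exponentially with the accumulated strain.

\subsection{Structure of the paper}
Section \ref{sec:prel} collects linear tools. Admissible laws and suitable weak solutions are defined in Section \ref{sec:laws}. Section \ref{sec:end} contains the endpoint estimate, and Section \ref{sec:int} the gain of integrability near almost every path. We prove Theorem \ref{thm:ereg} in Section \ref{sec:exc}, and Theorems \ref{thm:main} and \ref{thm:general} in Section \ref{sec:sing}. Suitable weak solutions are constructed in Appendix \ref{app}.

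\section{Preliminaries}\label{sec:prel}
\subsection{Notation}
We take $d=3$ unless stated otherwise; Remark \ref{rem:2d} reduces the planar case to this one. Functions on $\T^3$ are identified with periodic functions on $\R^3$. We set $(\nabla u)_{ij}=\partial_ju_i$ and $(\dv\sigma)_i=\partial_j\sigma_{ij}$. The time $T<\infty$ is arbitrary, constants may depend on it, and $L^sY$ stands for $L^s((0,T),Y)$. Open sets in spacetime are relatively open in $\{t\geq0\}$. For non-integer $\theta>0$, $C^\theta$ is the usual H\"older space in $x$. A number is dyadic if it is an integer power of $2$.

\subsection{Singular points}
A point of spacetime is regular if it has a neighbourhood in which all space derivatives of $u$ and $\sigma$ are locally bounded. The remaining points form the closed set $\Sing$.

\subsection{The Stokes kernel}
Let $\mathbb P$ be the Leray projection and let $\Gamma(\cdot,t)$ be the kernel of $e^{t\Delta}\mathbb P\dv$ on $\R^3$, with $\Gamma=0$ for $t\le0$. It satisfies Oseen's bounds (see \cite{LR})
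\begin{equation}\label{eq:oseen}
|\nabla^m\Gamma(x,t)|\le C_m(|x|+\sqrt t)^{-4-m}\,.
\end{equation}
We write $*$ for convolution in spacetime, extending functions by zero to $t<0$, and put $\cT F:=\nabla(\Gamma*F)$. By maximal regularity for the heat equation, $\cT$ is bounded on $L^q(\R^3\times\R)$ and on $L^q(\T^3\times(0,t))$ for $1<q<\infty$, uniformly in $t$. Let $I$ be the convolution with $(|x|+\sqrt t)^{-4}\mathbf 1_{0<t<T}$. This kernel belongs to $L^1L^r$ for $1\le r<\frac32$, so by Young's inequality
\begin{equation}\label{eq:young}
I:L^\infty L^3\to L^\infty L^q\qquad\text{for every }q<\infty\,.
\end{equation}

Fix $\varphi\in C_c^\infty(B_1\times(-1,1))$ equal to $1$ on $B_{1/2}\times(-\frac14,\frac14)$, and set
\[
\Gamma^\lambda:=\varphi(x/\lambda,t/\lambda^2)\,\Gamma\,,\qquad\cT^\lambda F:=\nabla(\Gamma^\lambda*F)\,,\qquad\cT_\lambda:=\cT^\lambda-\cT^{\lambda/2}\,.
\]
We record three properties.
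\begin{itemize}
\item[(T1)] $\cT^\lambda$ is bounded on $L^q(\R^3\times\R)$, uniformly in $\lambda$. Indeed, by Fourier inversion of $\varphi$, it is an average of modulations of $\cT$ plus a convolution whose kernel is bounded in $L^1$.
\item[(T2)] The kernel $k_\lambda$ of $\cT_\lambda$ is the space gradient of a function supported in $B_\lambda\times[0,\lambda^2]$, and $|\nabla^mk_\lambda|\le C_m\lambda^{-5-m}$.
\item[(T3)] For periodic $F$ and $t\le T$, $|\nabla^m(\Gamma-\Gamma^\lambda)*F|\le C_{m,\lambda}\norm F_{L^1L^1}$.
\end{itemize}

\begin{lemma}\label{lem:local}
Let $F\in L^1L^1$ and let $O\subset\T^3\times[0,T]$ be relatively open.
\begin{itemize}
\item[(a)] If $F\in L^{12}_{loc}(O)$, then $\cT F\in L^{12}$ and $\Gamma*F\in L^\infty C^{1/2}$, locally in $O$.
\item[(b)] If $F\in L^\infty C^\theta$ locally in $O$, with $\theta>0$ not an integer, then the same holds for $\cT F$.
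\end{itemize}
\end{lemma}
\begin{proof}
By (T3) we may replace $\Gamma$ by $\Gamma^\lambda$ with $\lambda$ small. Then (a) follows from (T1) and H\"older's inequality, since \eqref{eq:oseen} gives $\Gamma^\lambda\in L^{12/11}$ and $\norm{\Gamma^\lambda(\cdot+h,\cdot)-\Gamma^\lambda}_{L^{12/11}}\le C|h|^{7/12}$. In (b) we may differentiate and assume $\theta<1$. By (T2), $|\cT_\mu F|+\mu|\nabla\cT_\mu F|\le C\mu^\theta$, and we sum over $\mu=2^{-j}\lambda$.
\end{proof}

\subsection{Lorentz spaces and maximal functions}
We use the norm $\norm f_{q,1}:=\int_0^\infty|\{|f|>\lambda\}|^{1/q}d\lambda$ on $L^{q,1}(\T^3)$, and the inequalities
\begin{equation}\label{eq:lorentz}
\norm f_{3,1}\le C\norm f_{L^2}^{1/2}\norm f_{L^6}^{1/2}\,,\qquad\norm{fg}_{3/2,1}\le C\norm f_{H^1}\norm g_{L^2}\,.
\end{equation}
The second one comes from the embedding $H^1\subset L^{6,2}$. We denote by $\mathcal M$ the Hardy--Littlewood maximal function in space, and set
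\[
\mathcal M_*f(x):=\sup_{0<r<1/2}r^{-1}\norm{f\mathbf 1_{B_r(x)}}_{3,1}\,.
\]
Stein \cite{St} proved that $\mathcal M_*$ maps $L^{3,1}$ to weak $L^3$, and that a function $v$ with $\nabla v\in L^{3,1}$ has a continuous representative. We need these results in the form
\begin{equation}\label{eq:stein}
\norm{\mathcal M_*f}_{L^2(\T^3)}\le C\norm f_{3,1}\,,\qquad\operatorname*{osc}_{B}v\le C\norm{\mathbf 1_B\nabla v}_{3,1}\quad\text{for every ball }B\,.
\end{equation}

\subsection{Flows}
A \emph{path} is an absolutely continuous solution of $\dot\gamma=u(\gamma,t)$. By DiPerna and Lions \cite{DL}, a divergence-free field $u\in L^2H^1$ has a unique flow $X$ such that $X(\cdot,a)$ is a path starting from $a$ for almost every $a$, and each $X(t,\cdot)$ preserves Lebesgue measure. These maps are invertible up to null sets. Moreover, if divergence-free Lipschitz fields converge to $u$ in $L^1L^1$, their flows converge to $X$ in measure. We write $f^\sharp(a,t):=f(X(t,a),t)$ and define the integral along the flow by
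\[
(\cI f)^\sharp(a,t):=\int_0^tf^\sharp(a,s)\,ds\,,\qquad\text{so that}\qquad\norm{\cI f(t)}_{L^q}\le\int_0^t\norm{f(s)}_{L^q}\,ds\,.
\]

\section{Constitutive laws and suitable weak solutions}\label{sec:laws}
\subsection{Admissible laws}
In this section $d\in\{2,3\}$, and $\mathbb M_0$ is the space of traceless $d\times d$ matrices.

\begin{definition}\label{def:law}
An admissible law is a family of maps $\cS_t:\T^d\times L^1((0,t),\mathbb M_0)\to\R^{d\times d}$, $t\ge0$, such that $t\mapsto\cS_t(a,A|_{(0,t)})$ is continuous for every $a$ and every locally integrable $A$, and such that for every $T$, uniformly in $t\le T$:
\begin{itemize}
\item[(H1)] $|\cS_t(a,A)|\le K(1+\norm A_{L^1(0,t)})$ for a constant $K$;
\item[(H2)] $\cS_t$ is $C^\infty$ in the sense of Fr\'echet, and each of its derivatives is bounded on bounded sets.
\end{itemize}
\end{definition}

Here $\cS_t(a,A)$ is the stress at time $t$ of a particle which starts at $a$ and experiences the velocity gradient $A(s)$ at time $s$. The initial state of the material is encoded in the dependence on $a$. For every $N$ there is $L(N)$ such that, for $t\le T$,
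\begin{equation}\label{eq:onesided}
|\cS_t(a,A)-\cS_t(a',B)|\le L(N)\big(|a-a'|+\norm{A-B}_{L^1(0,t)}\big)\qquad\text{if }\norm B_{L^1(0,t)}\le N\,,
\end{equation}
with no restriction on $A$. This follows from (H2) if $\norm{A-B}_{L^1}\le1$, and from (H1) otherwise.

\subsection{Examples}\label{sec:ex}\leavevmode

\emph{The corotational Oldroyd law.} Let $\cS_t(a,A):=\tau(t)$, where
\begin{equation}\label{eq:ode}
\dot\tau=W\tau-\tau W-\kappa\tau+\beta D\,,\qquad\tau(0)=\sigma_0(a)\,,
\end{equation}
and $D,W$ are the symmetric and antisymmetric parts of $A$. The matrix $W\tau-\tau W$ is orthogonal to $\tau$, so $|\tau(t)|\le|\sigma_0(a)|+|\beta|\norm A_{L^1}$, which is (H1). The Picard series of the linear equation \eqref{eq:ode} is affine in $\sigma_0(a)$ and is a power series in $A\in L^1$ with infinite radius of convergence. This gives (H2).

\emph{Integral laws.} Extend $A$ by zero to negative times and solve $\partial_tG(t,s)=A(t)G(t,s)$, $G(s,s)=\mathrm{Id}$. Let
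\[
\cS_t(a,A):=\int_0^\infty m(s)\,\Psi(G(t,t-s))\,ds\,,
\]
where $m\in L^1(0,\infty)$ and $\Psi$ is smooth on $SL_d(\R)$ with $|\Psi(G)|\le C\log(2+|G|)$. Since $|G|\le C\exp\norm A_{L^1}$ and $G$ is again an entire function of $A$, the law is admissible. One may take the Hencky strain $\Psi=\log(GG^{\mathsf T})$, or the Doi--Edwards strain with independent alignment, $\Psi=\fint_{\mathbb S^{d-1}}|Gn|^{-2}\,Gn\otimes Gn\,dn$.

\emph{The Doi model} (dilute rods, without viscous stress). Given a smooth $f_0\ge0$ on $\T^d\times\mathbb S^{d-1}$, solve
\[
\partial_tf=\Delta_nf+\mathcal D_Af\,,\qquad\mathcal D_Af:=-\dv_n\big((An-(n\cdot An)n)f\big)\,,\qquad f(0)=f_0(a,\cdot)\,,
\]
and let $\cS_t(a,A):=\int(d\,n\otimes n-\mathrm{Id})f(t)\,dn$. Positivity and conservation of mass make $\cS_t$ bounded. By energy estimates, the solution operator $U_A(t,s)$ has norm at most $C_k\exp(C_k\norm A_{L^1})$ on $H^k(\mathbb S^{d-1})$. Iterating the identity
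\[
U_{A+B}(t,0)=U_A(t,0)+\int_0^tU_A(t,s)\,\mathcal D_{B(s)}\,U_{A+B}(s,0)\,ds
\]
gives a Taylor expansion in $B\in L^1$ of any order, each order costing one derivative of $f_0$. Its coefficients are bounded and Lipschitz in $A$ on bounded sets. This proves (H2).

\subsection{Suitable weak solutions}
For a divergence-free $u\in L^2H^1$ we define the stress $\sigma[u]$, at every time, by
\begin{equation}\label{eq:law}
\sigma[u]^\sharp(a,t):=\cS_t\big(a,(\nabla u)^\sharp(a,\cdot)\big)\,.
\end{equation}
By (H1) it belongs to $L^\infty L^2$, because
\begin{equation}\label{eq:growth}
|\sigma[u]|\le K+K\,\cI|\nabla u|\,.
\end{equation}

\begin{definition}\label{def:sws}
A pair $(u,\sigma)$ in the class \eqref{eq:class} is a suitable weak solution if $\sigma=\sigma[u]$, $u$ is weakly continuous in $L^2$ with $u(0)=u_0$, \eqref{eq:NS} holds in distributions with $-\Delta p=\dv\dv(u\otimes u-\sigma)$, and
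\begin{equation}\label{eq:LEI}
\begin{split}
\int|u|^2\phi(\cdot,t)&+2\int_0^t\!\!\int|\nabla u|^2\phi\le\int|u_0|^2\phi(\cdot,0)\\
&+\int_0^t\!\!\int|u|^2(\partial_t\phi+\Delta\phi)+(|u|^2+2p)\,u\cdot\nabla\phi-2\sigma:\nabla(u\phi)
\end{split}
\end{equation}
for almost every $t$ and all smooth $\phi\ge0$ on $\T^d\times[0,\infty)$.
\end{definition}

For $d=3$, such a solution satisfies Duhamel's formula
\begin{equation}\label{eq:duhamel}
u=e^{t\Delta}u_0+\Gamma*F\,,\qquad\nabla u=\nabla e^{t\Delta}u_0+\cT F\,,\qquad F:=\sigma-u\otimes u\,.
\end{equation}

\begin{remark}[Eulerian formulation]\label{rem:euler}
In the class \eqref{eq:class}, equation \eqref{eq:Old} with datum $\sigma_0$ holds in distributions if and only if $\sigma=\sigma[u]$ for the law \eqref{eq:ode}. Indeed, write it as $(\partial_t+u\cdot\nabla)\sigma=H$ with $H\in L^1L^1$. Mollifying in space produces an error which tends to zero in $L^1L^1$, by the commutator lemma of \cite{DL}. Integrating along $X$ and passing to the limit gives $\sigma^\sharp=\sigma_0+\int_0^tH^\sharp\,ds$, which is \eqref{eq:ode}. The converse follows by changing variables in the weak formulation.
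\end{remark}

\begin{remark}[The planar case]\label{rem:2d}
If $d=2$, a weak solution of \eqref{eq:NS} in the class \eqref{eq:class} has $u\in L^4L^4$ and $\partial_tu\in L^2H^{-1}$, so \eqref{eq:LEI} holds with equality. A planar admissible law extends to $d=3$: apply it to the traceless part of the upper $2\times2$ block of $A$, and complete the result by zeros. Planar suitable weak solutions are then exactly the three-dimensional ones which are independent of $x_3$ and have $u_3=0$.
\end{remark}

\begin{theorem}\label{thm:exist}
For every admissible law there is a suitable weak solution on $\T^d\times[0,\infty)$.
\end{theorem}

The proof is in Appendix \ref{app}. In the next three sections $(u,\sigma)$ is a suitable weak solution and $d=3$.

\section{An endpoint estimate}\label{sec:end}
We cannot appeal to maximal regularity in $L^sL^{3,1}$. We therefore turn \eqref{eq:growth} into a linear equation, solve it in every $L^q$, and interpolate only afterwards.

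\begin{lemma}\label{lem:volterra}
Let $G,h\in L^2L^2$, with $h\ge0$ and $|G|\le K\,\cI|\cT G|+h$. Then $G=\mathcal Lh$ for a linear operator $\mathcal L$ which is bounded on $L^qL^q$ and on $L^\infty L^q$ for every $q\in[2,\infty)$, with norms depending only on $q,K,T$.
\end{lemma}
\begin{proof}
There are measurable matrix fields $m,m'$ of norm at most $1$ such that $|\cT G|=m':\cT G$ and $G=m\,(K\cI|\cT G|+h)$. Thus $G=\mathcal VG+mh$, where $\mathcal Vf:=Km\,\cI(m':\cT f)$ is linear in $f$. We have
\[
\norm{\mathcal Vf(t)}_{L^q}^q\le C\int_0^t\norm{f(s)}_{L^q}^q\,ds\,.
\]
Hence $\mathcal V^n$ has norm at most $((CT)^n/n!)^{1/q}$ on $L^qL^q$, and $\mathcal Lf:=\sum_{n\ge0}\mathcal V^n(mf)$ is bounded there. The case $q=2$ gives $G=\mathcal Lh$. The identity $\mathcal Lf=mf+\mathcal V\mathcal Lf$ gives the bound on $L^\infty L^q$.
\end{proof}

\begin{prop}\label{prop:end}
We have $\cT(u\otimes u)\in L^1L^{3,1}$, $\sigma\in L^\infty L^3$ and $\cT\sigma\in L^2L^{3,1}$, with bounds depending only on $K$, $T$, $u_0$ and $\norm u_{L^2H^1}$.
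\end{prop}
\begin{proof}
\textit{Step 1: The convective term.}
The kernel of $\nabla e^{t\Delta}\mathbb P$ obeys \eqref{eq:oseen}. For $t\le T$ its periodization has $L^1$ norm at most $Ct^{-1/2}$ and $L^{3,1}$ norm at most $Ct^{-3/2}$. If $|f|\le\mathbf 1_E$, then
\[
\int_0^T\norm{\nabla e^{t\Delta}\mathbb Pf}_{3,1}\,dt\le C\int_0^\infty\min\big\{t^{-1/2}|E|^{1/3},\,t^{-3/2}|E|\big\}\,dt\le C|E|^{2/3}\,.
\]
Writing a general $f$ as $\int_0^\infty\frac f{|f|}\mathbf 1_{|f|>\lambda}\,d\lambda$, we bound the left-hand side by $C\norm f_{3/2,1}$. We apply this to $f=u\cdot\nabla u(s)$ and integrate in $s$. By \eqref{eq:lorentz}, the function $w:=|\cT(u\otimes u)|$ satisfies $\norm w_{L^1L^{3,1}}\le C\norm u_{L^2H^1}^2$.

\textit{Step 2: The stress.}
By \eqref{eq:growth} and \eqref{eq:duhamel}, $|\sigma|\le K\cI|\cT\sigma|+h$ with $h:=C+K\cI w$. Thus $\sigma=\mathcal Lh$ by Lemma \ref{lem:volterra}. We decompose
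\[
\cI w=\int_0^T\!\!\int_0^\infty\mathbf 1_{\mathcal A(s,\lambda)}\,d\lambda\,ds\,,\qquad\mathcal A(s,\lambda):=\{(X(t,a),t):t>s,\ w^\sharp(a,s)>\lambda\}\,.
\]
Since $X$ preserves measure, every time slice of $\mathcal A(s,\lambda)$ has measure at most $\omega(s,\lambda):=|\{w(s)>\lambda\}|$. So $G:=\mathcal L\mathbf 1_{\mathcal A(s,\lambda)}$ satisfies $\norm G_{L^\infty L^q}+\norm{\cT G}_{L^2L^q}\le C\omega^{1/q}$ for $q=2$ and $q=6$. By \eqref{eq:lorentz},
\[
\norm G_{L^\infty L^3}+\norm{\cT G}_{L^2L^{3,1}}\le C\omega(s,\lambda)^{1/3}\,.
\]
The constant part of $h$ is treated in the same way, with $\omega=1$. Finally $\iint\omega^{1/3}\,d\lambda\,ds=\norm w_{L^1L^{3,1}}$. As $\omega^{1/2}\le\omega^{1/3}$, the decomposition converges in $L^2L^2$ and commutes with $\mathcal L$ and $\cT$. Minkowski's inequality concludes the proof.
\end{proof}

In particular $\nabla u\in L^1L^{3,1}$, and $u(t)$ is continuous for almost every $t$. From now on paths refer to this representative of $u$. It remains true that $X(\cdot,a)$ is a path for almost every $a$.

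\section{Integrability near almost every path}\label{sec:int}
Let $\mathcal R_0$ be the open set of points near which $u\in L^{24}$, and let $\mathcal R_1\subset\mathcal R_0$ be the open set of points near which also $\sigma\in L^{12}$.

\subsection{The velocity}
The following argument adapts known ones to the force $\dv\sigma$. Step 1 is the iteration of \cite{CKN} in the form of \cite{Ku}, Step 2 follows \cite{OL}, and Step 3 follows \cite{RS}.

\begin{prop}\label{prop:R0}
For almost every $a$, the graph of $X(\cdot,a)$ lies in $\mathcal R_0$.
\end{prop}
\begin{proof}
For $t<0$ we set $u=u_0$, $p=0$ and $\sigma=u_0\otimes u_0-\nabla u_0$. This is a smooth steady solution of \eqref{eq:NS}, so the local energy inequality holds across $t=0$. Let $-\Delta\pi=\dv\dv(u\otimes u)$, with $p$ and $\pi$ of zero mean, and let $\tilde\sigma:=\sigma-(p-\pi)\mathrm{Id}$. Replacing $(p,\sigma)$ by $(\pi,\tilde\sigma)$ does not change \eqref{eq:LEI}. On the interval $(-1,T+1)$ we have $u\in L^3L^3$, $\pi\in L^{3/2}L^{3/2}$ and $\norm{\tilde\sigma(t)}_{L^2}^2\le M$ for some $M$.

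\textit{Step 1: A Morrey estimate.}
For $Q_r=B_r(x_0)\times(t_0-r^2,t_0)$ put $\mathsf C(r):=r^{-2}\int_{Q_r}|u|^3$ and $\mathsf D(r):=r^{-2}\int_{Q_r}|\pi|^{3/2}$. Let $\delta\le\frac14$. We test with $(\delta r)^2$ times the backward heat kernel with pole $(x_0,t_0+\delta^2r^2)$, cut off between $Q_{r/2}$ and $Q_r$. This function $\phi$ satisfies $\phi\ge c(\delta r)^{-1}$ on $Q_{\delta r}$, and on $Q_r$
\[
\phi\le C(\delta r)^{-1}\,,\qquad|\nabla\phi|\le C(\delta r)^{-2}\,,\qquad|\partial_t\phi+\Delta\phi|\le C\delta^2r^{-3}\,.
\]
Hence $2|\tilde\sigma:\nabla(u\phi)|\le|\nabla u|^2\phi+\delta^2r^{-3}|u|^2+C_\delta r^{-1}|\tilde\sigma|^2$, and we obtain
\[
\frac1{\delta r}\Big(\sup_{t_0-\delta^2r^2<t<t_0}\int_{B_{\delta r}(x_0)}|u|^2+\int_{Q_{\delta r}}|\nabla u|^2\Big)\le C\delta^2\mathsf C(r)^{2/3}+C_\delta\big(\mathsf C(r)+\mathsf D(r)+Mr\big)\,.
\]
By Sobolev's inequality the left-hand side controls $\mathsf C(\delta r)^{2/3}$. Splitting $\pi$ into a singular integral of $\mathbf 1_{B_r(x_0)}u\otimes u$ and a harmonic function gives $\mathsf D(\delta r)\le C\delta\mathsf D(r)+C\delta^{-2}\mathsf C(r)$. Therefore $Y(r):=\mathsf C(r)+\delta^3\mathsf D(r)+Mr$ satisfies
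\[
Y(\delta r)\le C\delta\,Y(r)+C_\delta Y(r)^{3/2}\,.
\]
We fix $\delta$, and then $\eps_0$, so that $Y(r)\le2\eps_0$ implies $Y(\delta r)\le\delta^{1/2}Y(r)$. Let $Q_r^*(x,t):=B_r(x)\times(t-r^2,t+r^2)$. Suppose that $r\le\frac14$, $Mr\le\eps_0$ and
\begin{equation}\label{eq:ckn}
\int_{Q^*_{2r}(x,t)}|u|^3+|\pi|^{3/2}\le\eps_0r^2\,.
\end{equation}
Then $Y(r)\le2\eps_0$ for all $(x_0,t_0)\in Q_r^*(x,t)$. By iteration, $\int_{Q_s}|u|^3\le Cs^{5/2}$ for all such centres and all $s\le r$.

\textit{Step 2: Condition \eqref{eq:ckn} implies $(x,t)\in\mathcal R_0$.}
Write $f\in M^{m,\ell}$ if $\int_{Q_s}|f|^m\le Cs^{5(1-m/\ell)}$ on all cylinders. The parabolic form of Adams' theorem (see \cite{Ad,LR}) states that $I$ maps $M^{m,\ell}$ to $M^{m',\ell'}$ if $1<m\le\ell<5$, $\frac1{\ell'}=\frac1\ell-\frac15$ and $\frac{m'}{\ell'}=\frac m\ell$. By \eqref{eq:duhamel},
\[
|u|\le|e^{t\Delta}u_0|+C\,I|\sigma|+C\,I|u|^2\,.
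\]
The first two terms lie in every $L^q$ with $q<\infty$, by \eqref{eq:young} and Proposition \ref{prop:end}. The part of $|u|^2$ away from $(x,t)$ contributes a function which is bounded near $(x,t)$. Thus, if $u\in M^{\ell/2,\ell}$ near $(x,t)$ with $5<\ell<10$, then $u\in M^{\ell'/2,\ell'}$ in a smaller neighbourhood, where $\frac1{\ell'}=\frac2\ell-\frac15$. Step 1 gives $\ell=6$, and we reach $\frac{15}2$ and then $15$. One more application, with $\ell$ just below $10$, gives $\ell'\ge48$. Hence $u\in L^{24}$ near $(x,t)$.

\textit{Step 3: Almost no path meets the complement of $\mathcal R_0$.}
Let $r$ be small. Among the points outside $\mathcal R_0$ with $0\le t\le T$, choose a maximal family whose cylinders $Q_{2r}^*$ are disjoint. Since \eqref{eq:ckn} fails for them, there are at most $Cr^{-2}$ of them, and the cylinders $Q_{4r}^*$ cover all such points. Let $\zeta$ be a cut-off function between one of these $Q_{4r}^*$ and $Q_{8r}^*$. The set of labels $a$ whose path meets $Q_{4r}^*$ has measure at most
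\[
\int\sup_t\zeta^\sharp\,da\le\int\zeta(\cdot,0)+\iint|\partial_t\zeta|+|u||\nabla\zeta|\le Cr^3+Cr^{-1}r^{10/3}\norm u_{L^3L^3}\le Cr^{7/3}\,.
\]
The total is at most $Cr^{1/3}$. We let $r\to0$ and then $T\to\infty$.
\end{proof}

\subsection{The stress}
\begin{prop}\label{prop:R1}
For almost every $a$, the graph of $X(\cdot,a)$ lies in $\mathcal R_1$.
\end{prop}
\begin{proof}
\textit{Step 1: A cut-off function which decreases along paths.}
Exhaust $\mathcal R_0$ by increasing open sets $O_j$ with compact closure in $\mathcal R_0$. By Lemma \ref{lem:local}, $\cT(u\otimes u)\in L^{12}(O_j)$. Together with Proposition \ref{prop:end}, this gives $\mathbf 1_{O_j}\nabla u\in L^2L^{3,1}$. By \eqref{eq:stein}, $g_j:=\mathcal M_*(\mathbf 1_{O_j}\nabla u)\in L^2L^2$. So, for almost every $a$, the path $\gamma=X(\cdot,a)$ lies in $\mathcal R_0$ and $g_j^\sharp(a,\cdot)\in L^2(0,T)$ for all $j$.

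Fix such an $a$, and choose $j$ and $r_0<\frac14$ with $B_{2r_0}(\gamma(t))\times\{t\}\subset O_j$ for $t\le T$. By \eqref{eq:stein}, for almost every $t$,
\begin{equation}\label{eq:lip}
|u(x,t)-u(\gamma(t),t)|\le g(t)|x-\gamma(t)|\qquad\text{for all }x\in B_{r_0}(\gamma(t))\,,
\end{equation}
where $g:=Cg_j^\sharp(a,\cdot)\in L^2(0,T)$. Averaging \eqref{eq:lip} in $x$ shows that $\dot\gamma\in L^2(0,T)$. We set
\[
R(t):=r_0\exp\Big(-\int_0^tg\Big)\,,\qquad\chi(x,t):=\Big(1-\frac{|x-\gamma(t)|}{R(t)}\Big)_+\,.
\]
By \eqref{eq:lip}, for any path $x(\cdot)$ the ratio $|x(t)-\gamma(t)|/R(t)$ is non-decreasing while it is less than $1$. Hence $\chi$ is non-increasing along every path, and \eqref{eq:growth} implies
\begin{equation}\label{eq:chi}
|\chi\sigma|\le K+K\,\cI(\chi|\nabla u|)\,.
\end{equation}
Moreover $|\chi(x,t)-\chi(y,s)|\le C(|x-y|+|t-s|^{1/2})$, because $\dot\gamma$ and $\dot R$ are in $L^2$.

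\textit{Step 2: Gain of integrability.}
The commutator $\chi\cT-\cT\chi$ has kernel $\nabla\Gamma(x-y,t-s)(\chi(x,t)-\chi(y,s))$, and is therefore dominated by a multiple of $I$. Since $\sigma\in L^\infty L^3$, \eqref{eq:young} shows that
\[
H:=\chi\nabla u-\cT(\chi\sigma)=\chi\nabla e^{t\Delta}u_0-\chi\cT(u\otimes u)+(\chi\cT-\cT\chi)\sigma
\]
belongs to $L^{12}L^{12}$. By \eqref{eq:chi}, Lemma \ref{lem:volterra} applies to $G=\chi\sigma$ with $h=K+K\cI|H|\in L^{12}L^{12}$. We conclude that $\chi\sigma\in L^{12}L^{12}$. As $\chi$ is continuous and equals $1$ on the graph of $\gamma$, the point $(\gamma(t),t)$ lies in $\mathcal R_1$ for all $t<T$. Finally we let $T\to\infty$.
\end{proof}

\section{Decay of the excess and proof of Theorem \ref{thm:ereg}}\label{sec:exc}
Let $z:[0,t_0]\to\T^3$ be a curve, with $t_0\le T$, and let $k\ge0$. The excess of degree $k$ of a function $f$ along $z$ is
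\[
e_k(f;r,t):=\min_{\deg P\le k}\Big(\fint_{B_r(z(t))}|f(x,t)-P(x)|^4\,dx\Big)^{1/4}\,,\qquad E_k(f;r,t):=\norm{e_k(f;r,\cdot)}_{L^4(0,t)}\,.
\]
For $k=0$, taking $P$ equal to the average of $f$ loses at most a factor $2$. All radii in this section are dyadic.

\subsection{The excess of the velocity gradient}
\begin{lemma}\label{lem:linear}
Let $r_0\le\frac18$, $|\dot z|\le1/r_0$ and $k<\theta<k+1$. Assume that $\sigma\in L^4$ and $u\otimes u\in L^\infty C^\theta$ on $\{|x-z(t)|<r_0\}$. Then, for $r\le r_0/4$ and $t\le t_0$,
\begin{equation}\label{eq:linear}
E_k(\nabla u;r,t)\le C_k\sum_{r\le\mu\le r_0}\Big(\frac r\mu\Big)^{k+1}E_k(\sigma;\mu,t)+C_*r^\theta\,.
\end{equation}
The constant $C_k$ depends only on $k$. The constant $C_*$ depends only on $k,\theta,r_0,T,u_0,\norm F_{L^1L^1}$ and the H\"older bound for $u\otimes u$.
\end{lemma}
\begin{proof}
We lift $z$ to $\R^3$ and split
\[
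\nabla u=\cT^rF+\sum_{r<\lambda\le r_0/4}\cT_\lambda F+\Big((\cT-\cT^{r_0/4})F+\nabla e^{t\Delta}u_0\Big)\,.
\]
By (T3) and Taylor's formula, the last bracket has excess at most $C_*r^{k+1}$. If $x\in B_r(z(t))$ and $r\le\lambda\le r_0/4$, the value $\cT^\lambda F(x,t)$ involves only points $(y,s)$ with $t-\lambda^2<s<t$ and
\[
|y-z(s)|<\lambda+r+\lambda^2/r_0<4\lambda\,.
\]
By (T2), $\nabla^{k+1}k_\lambda$ annihilates polynomials of degree $k$ at each time. Hence
\[
e_k(\cT_\lambda F;r,t)\le Cr^{k+1}\sup_{B_r(z(t))}|\nabla^{k+1}\cT_\lambda F|\le C\Big(\frac r\lambda\Big)^{k+1}\frac1{\lambda^2}\int_{(t-\lambda^2)_+}^te_k(F;4\lambda,s)\,ds\,.
\]
Young's inequality in time gives $E_k(\cT_\lambda F;r,t)\le C(r/\lambda)^{k+1}E_k(F;4\lambda,t)$.

Let $P(\cdot,s)$ realize $e_k(F;4r,s)$. On $B_r(z(t))$ we have $\cT^rF=\cT^r\big((F-P)\mathbf 1_{|y-z(s)|<4r}\big)+\nabla(\Gamma^r*P)$. The last term is a polynomial in $x$ of degree at most $k$. By (T1), and since $\cT^r$ involves only earlier times, $E_k(\cT^rF;r,t)\le CE_k(F;4r,t)$. To conclude, we insert $E_k(F;\mu,t)\le E_k(\sigma;\mu,t)+C_*\mu^\theta$ and sum, using $\theta<k+1$.
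\end{proof}

\subsection{The excess of the stress}
Write $b_\rho(t):=[\nabla u(t)]_{B_\rho(z(t))}$.

\begin{lemma}\label{lem:tube}
For every $N'$ there are $\eta>0$, a dyadic $\Lambda\ge4$ and $C_1$, depending only on $N'$, $T$ and the law, with the following property. Let $z$ be a path, $\rho\le\frac18$, and assume
\begin{equation}\label{eq:tubehyp}
\norm{b_\rho}_{L^1(0,t_0)}\le N'\,,\qquad E_0(\nabla u;\rho,t_0)\le\eta\,.
\end{equation}
Then, for $t\le t_0$, a path which is in $B_{\rho/\Lambda}(z(t))$ at time $t$ lies in $B_{\rho/2}(z(s))$ at all earlier times $s$, and
\begin{equation}\label{eq:nonlinear}
e_0(\sigma;\rho/\Lambda,t)\le C_1\big(\rho+E_0(\nabla u;\rho,t)\big)\,.
\end{equation}
\end{lemma}
\begin{proof}
Since $4>3$, Morrey's inequality shows that a path $x$ satisfies
\[
|\dot x-\dot z|\le|b_\rho|\,|x-z|+C\rho\,e_0(\nabla u;\rho,s)
\]
while it stays in $B_\rho(z(s))$. Going backwards from time $t$, Gr\"onwall's lemma gives $|x-z|\le e^{N'}\rho\,(\Lambda^{-1}+CT^{3/4}\eta)$. This is less than $\rho/2$ for $\Lambda$ large and $\eta$ small, which proves the first claim. By \eqref{eq:onesided}, for almost every $a$ with $X(t,a)\in B_{\rho/\Lambda}(z(t))$,
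\[
|\sigma^\sharp(a,t)-\cS_t(z(0),b_\rho)|\le L(N')\Big(\rho+\int_0^t|(\nabla u)^\sharp(a,s)-b_\rho(s)|\,ds\Big)\,.
\]
We take the $L^4$ average over these labels. At time $s$ they are mapped into $B_\rho(z(s))$ with their measure preserved, so the integrand contributes at most $2\Lambda^{3/4}e_0(\nabla u;\rho,s)$. This gives \eqref{eq:nonlinear}.
\end{proof}

\begin{prop}[Excess decay]\label{prop:decay}
Under the hypotheses of Theorem \ref{thm:ereg}, with $\eps$ small enough, $\nabla u$ is bounded in a neighbourhood of the graph of $\gamma$ in $\T^3\times[0,T]$.
\end{prop}
\begin{proof}
Take $\eta,\Lambda,C_1$ from Lemma \ref{lem:tube} with $N'=N+2$. The constants $C,C_2,C_3$ below depend only on $N$, $T$ and the law.

\textit{Step 1: Choice of the initial scale.}
By Lemma \ref{lem:local}, $u\in L^\infty C^{1/2}$ and $\nabla u\in L^{12}$ near the graph of $\gamma$. Choose $r_0\le\frac1{16}$ so small that these bounds, $\sigma\in L^{12}$ and $r_0|u|\le1$ hold on $\{|x-\gamma(t)|\le2r_0\}$, and that \eqref{eq:small} holds for $r\le2r_0$. Let $C_*$ be the corresponding constant of Lemma \ref{lem:linear} for $k=0$ and $\theta=\frac12$. Fix $R\le\min\{r_0/8,\eps\}$ with $C_*R^{1/2}\le\eps$.

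Along $\gamma$, \eqref{eq:linear} gives $E_0(\nabla u;\rho,T)\le C\eps$ for $\rho=R$ and $\rho=2R$. Thus Lemma \ref{lem:tube} applies to $\gamma$ with $\rho=R$ if $\eps$ is small. Fix $t_0\le T$ and $x_0\in B_{R/\Lambda}(\gamma(t_0))$. By Carath\'eodory's existence theorem and that lemma, there is a path $z$ on $[0,t_0]$ with $z(t_0)=x_0$ and $|z-\gamma|\le R$.

From now on all quantities are taken along $z$. Since $B_\mu(z(t))\subset B_{2\mu}(\gamma(t))$ for $\mu\ge R$, we have, for small $\eps$,
\begin{equation}\label{eq:start}
E_0(\sigma;\mu,t_0)\le2\eps\quad\text{for }R\le\mu\le r_0\,,\qquad\norm{b_R}_{L^1(0,t_0)}\le N+C\eps\le N+1\,.
\end{equation}

\textit{Step 2: Induction on the scale.}
For $r_1\le R$ consider the bounded non-decreasing function
\[
m_{r_1}(t):=\max_{r_1\le r\le R}(R/r)^{1/2}E_0(\sigma;r,t)\,.
\]
By \eqref{eq:linear}, \eqref{eq:start} and the choice of $R$,
\begin{equation}\label{eq:grad}
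E_0(\nabla u;\rho,t)\le C(\rho/R)^{1/2}\big(m_{r_1}(t)+\eps\big)\qquad\text{for }r_1\le\rho\le R\,.
\end{equation}
We claim that $m_{r_1}(t_0)\le C_2\eps$ for all $r_1$, with a constant $C_2\ge2\Lambda^2$ fixed below. For $r_1\ge R/\Lambda$, inclusion of balls and \eqref{eq:start} give $m_{r_1}\le2\Lambda^2\eps$.

Assume the claim for some $r_1\le R/\Lambda$. Since $|b_{\rho/2}-b_\rho|\le Ce_0(\nabla u;\rho,\cdot)$, summing \eqref{eq:grad} over the scales gives
\[
\norm{b_\rho}_{L^1(0,t_0)}\le N+1+C(C_2+1)\eps\,,\qquad E_0(\nabla u;\rho,t_0)\le C(C_2+1)\eps
\]
for $r_1\le\rho\le R$. Thus \eqref{eq:tubehyp} holds at all these scales, provided that
\begin{equation}\label{eq:eps}
C(C_2+1)\eps\le\min\{1,\eta\}\,.
\end{equation}
For $r_1/2\le r\le R/\Lambda$ we may then use \eqref{eq:nonlinear} and \eqref{eq:grad} with $\rho=\Lambda r$. Recalling that $R\le\eps$, we find
\begin{equation}\label{eq:decay}
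(R/r)^{1/2}e_0(\sigma;r,t)\le C_3\big(\eps+m_{r_1/2}(t)\big)\qquad\text{for all }t\le t_0\,,
\end{equation}
where $C_3$ does not depend on $C_2$. Integrating the fourth power in time,
\[
m_{r_1/2}(t)^4\le(2\Lambda^2\eps)^4+8C_3^4\int_0^t\big(\eps^4+m_{r_1/2}(s)^4\big)\,ds\,.
\]
Gr\"onwall's lemma gives $m_{r_1/2}(t_0)\le C_2\eps$ with $C_2^4:=(16\Lambda^8+8C_3^4T)\exp(8C_3^4T)$. We fix this $C_2$, and then $\eps$ satisfying \eqref{eq:eps}. The induction is complete.

\textit{Step 3: Conclusion.}
By \eqref{eq:decay}, $e_0(\sigma;r,t_0)\le C(r/R)^{1/2}$ for all $r\le R/\Lambda$. This holds for every $t_0\le T$ and every centre $x_0\in B_{R/\Lambda}(\gamma(t_0))$. By Campanato's theorem \cite{Ca}, $\sigma\in L^\infty C^{1/2}$ near the graph of $\gamma$. The same is then true of $F$, and of $\nabla u$ by Lemma \ref{lem:local}.
\end{proof}

\subsection{Higher regularity}
The relation between $\sigma$ and $\nabla u$ has order zero in both directions, so Schauder estimates alone gain nothing. We use the excess of higher degree instead.

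Let $\mathcal O$ be the open set where $\nabla u$ is locally bounded. Let $\mathcal U$ be the set of points of $\mathcal O$ whose backward path stays in $\mathcal O$ down to time $0$. By the Cauchy--Lipschitz theory, $\mathcal U$ is open and contains the backward path of each of its points.

\begin{prop}\label{prop:smooth}
Every point of $\mathcal U$ is regular.
\end{prop}
\begin{proof}
By \eqref{eq:growth}, $\sigma$ is locally bounded in $\mathcal U$. We prove by induction on $k\ge0$ that $\sigma,\nabla u\in L^\infty C^{\theta}$ locally in $\mathcal U$ for all $\theta\in(k,k+1)$. Fix $\theta$. If $k=0$, set $\alpha=0$ and read $C^{\alpha}$ as bounded and $C^{1+\alpha}$ as Lipschitz. If $k\ge1$, choose $\alpha\in(k-1,k)$ so close to $k$ that
\begin{equation}\label{eq:alpha}
1+\alpha-(k+1)(k-\alpha)\ge\theta\,.
\end{equation}
In both cases \eqref{eq:alpha} holds and $\nabla u\in L^\infty C^\alpha$ locally in $\mathcal U$. In particular $u\otimes u\in L^\infty C^\theta$ locally.

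Let $z$ be the backward path from a point of a fixed compact subset of $\mathcal U$. These paths fill a compact subset of $\mathcal U$, so there is $r_0$ such that Lemma \ref{lem:linear} applies to all of them. The constants below are uniform in $z$. Let $Y_s$ be the flow map from time $t$ back to time $s$. There is a dyadic $\Lambda\geq1$ such that, for $\rho:=\Lambda r\le r_0/4$, the maps $Y_s$ send $B_r(z(t))$ into $B_\rho(z(s))$ and are bounded in $C^{1+\alpha}$.

\textit{Step 1: The analogue of \eqref{eq:nonlinear}.}
Let $P_s$ realize $e_k(\nabla u;\rho,s)$. It takes values in $\mathbb M_0$. In $L^4$ average on $B_\rho(z(s))$, it differs by $O(\rho^\alpha)$ from the Taylor polynomial of $\nabla u(s)$ of degree $k-1$ (which is zero if $k=0$). Therefore, on this ball, $|P_s|\le C$ and all derivatives of $P_s$ are bounded by $Cr^{\alpha-k}$. The map
\[
h:B_r(z(t))\to\T^3\times L^1((0,t),\mathbb M_0)\,,\qquad h(x):=\big(Y_0(x),\ s\mapsto P_s(Y_s(x))\big)
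\]
is thus uniformly bounded and has $C^{1+\alpha}$ norm at most $Cr^{\alpha-k}$. By (H2) and the chain rule, $\cS_t\circ h$ has $C^{1+\alpha}$ norm at most $Cr^{(k+1)(\alpha-k)}$. Since $k<1+\alpha\le k+1$, \eqref{eq:alpha} shows that $\cS_t\circ h$ is within $Cr^\theta$ of a polynomial of degree $k$. On the other hand, by \eqref{eq:onesided},
\[
|\sigma(x,t)-\cS_t(h(x))|\le C\int_0^t|\nabla u(\cdot,s)-P_s|(Y_s(x))\,ds
\]
for almost every $x\in B_r(z(t))$. As $Y_s$ preserves measure, we obtain
\begin{equation}\label{eq:high}
e_k(\sigma;r,t)\le Cr^\theta+CE_k(\nabla u;\Lambda r,t)\,.
\end{equation}

\textit{Step 2: Iteration.}
For $r_1\le r_0$ let $m(t):=\max_{r_1\le r\le r_0}r^{-\theta}E_k(\sigma;r,t)$. By \eqref{eq:high} and \eqref{eq:linear},
\[
r^{-\theta}e_k(\sigma;r,t)\le C+Cm(t)\qquad\text{for }r_1\le r\le r_0/(4\Lambda)\,.
\]
The same bound holds for the remaining $r\le r_0$ because $\sigma$ is bounded. Hence $m(t)^4\le C+C\int_0^tm^4$, and $m\le C$ independently of $r_1$. It follows that $e_k(\sigma;r,t)\le Cr^\theta$ for all $r\le r_0$. By Campanato's theorem \cite{Ca}, $\sigma\in L^\infty C^\theta$ locally in $\mathcal U$, and Lemma \ref{lem:local} gives the same for $\nabla u$.
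\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ereg}]
By Proposition \ref{prop:decay}, the points $(\gamma(t),t)$ with $t<T$ lie in $\mathcal O$, and hence in $\mathcal U$. They are regular by Proposition \ref{prop:smooth}.
\end{proof}

\section{The singular set and proof of Theorems \ref{thm:main} and \ref{thm:general}}\label{sec:sing}
\begin{proof}[Proof of Theorem \ref{thm:general}]
Existence is Theorem \ref{thm:exist}. By Remark \ref{rem:2d}, it suffices to consider a suitable weak solution with $d=3$.

\textit{Step 1: Almost every path consists of regular points.}
Exhaust $\mathcal R_1$ by increasing open sets $O_j$ with compact closure in $\mathcal R_1$. By Lemma \ref{lem:local}, the function $f_j:=\mathbf 1_{O_j}(1+|\nabla u|+|\sigma|)^4$ belongs to $L^3L^3$, and so does $\mathcal Mf_j$. Since $X$ preserves measure, Fubini's theorem and Proposition \ref{prop:R1} show that for almost every $a$ the path $\gamma=X(\cdot,a)$ has the following properties:
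\begin{itemize}
\item its graph lies in $\mathcal R_1$;
\item $t\mapsto\mathcal Mf_j(\gamma(t),t)$ is integrable on $(0,T)$ for every $j$;
\item for every $j$ and almost every $t$, $\gamma(t)$ is an $L^4$-Lebesgue point of $(\mathbf 1_{O_j}\sigma)(\cdot,t)$.
\end{itemize}
For some $j$, the set $O_j$ contains the balls $B_r(\gamma(t))\times\{t\}$ for all $t\le T$ and all small $r$. Both time integrands in \eqref{eq:small} are then bounded by $C\mathcal Mf_j(\gamma(t),t)$. So the first integral is bounded by some $N=N(a)$, and the second tends to zero as $r\to0$ by dominated convergence. Theorem \ref{thm:ereg} shows that $(\gamma(t),t)$ is regular for $t<T$. Letting $T\to\infty$ along the integers, we find a null set $Z$ such that the path of every $a\notin Z$ avoids $\Sing$.

\textit{Step 2: Time slices.}
Fix any $t\ge0$. The preimage under $X(t,\cdot)$ of the closed set $\{x:(x,t)\in\Sing\}$ is contained in $Z$. Since $X(t,\cdot)$ preserves measure, this closed set is null.
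\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The law \eqref{eq:ode} is admissible by Section \ref{sec:ex}. By Remark \ref{rem:euler}, its suitable weak solutions are the weak solutions of \eqref{eq:NS}--\eqref{eq:data} in the class \eqref{eq:class} which satisfy \eqref{eq:LEI}. By Remark \ref{rem:2d}, the last condition is automatic when $d=2$. Theorem \ref{thm:general} now gives the result.
\end{proof}

\appendix
\section{Existence of suitable weak solutions}\label{app}
We use the method of Lions and Masmoudi \cite{LM,LM2}, in which the defect of strong convergence is propagated along the flow.

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $d=3$. The construction preserves planar flows, so it also covers $d=2$.

\textit{Step 1: Approximation.}
Let $J=J_n$ be a standard mollifier in space at scale $1/n$. We solve
\begin{equation}\label{eq:approx}
\partial_tu+Ju\cdot\nabla u-\Delta u+\nabla p=\dv\sigma[Ju]\,,\qquad\dv u=0\,,\qquad u(0)=u_0
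\end{equation}
by iteration. Set $v_0=0$, and let $v_{i+1}$ solve the linear problem with drift $Jv_i$ and stress $\sigma[Jv_i]$. By the energy identity and \eqref{eq:growth}, the quantities $y_i(t):=\norm{v_i(t)}_{L^2}^2+\int_0^t\norm{\nabla v_i}_{L^2}^2$ satisfy $y_{i+1}(t)\le C+C\int_0^ty_i$. They are therefore bounded on $[0,T]$, uniformly in $i$ and $n$. For fixed $n$, the backward flow of $Jv$ and the field $\nabla Jv$ along it depend in a Lipschitz way on $v$, on bounded sets of $L^\infty L^2$. By \eqref{eq:onesided} so does $\sigma[Jv]$, and the energy estimate for differences reads
\[
\norm{(v_{i+1}-v_i)(t)}_{L^2}^2\le C_n\int_0^t\sup_{s'\le s}\norm{(v_i-v_{i-1})(s')}_{L^2}^2\,ds\,.
\]
Thus $v_i$ converges to a global solution $u_n$ of \eqref{eq:approx}, which satisfies the corresponding local energy equality.

Let $\sigma_n:=\sigma[J_nu_n]$ and let $X_n$ be the flow of $J_nu_n$. The proof of Proposition \ref{prop:end} applies with $X_n$, $J_n\cT$ and $J_nu_n\cdot\nabla u_n$ in place of $X$, $\cT$ and $u\cdot\nabla u$. It bounds $\sigma_n$ in $L^\infty L^3$. By the Aubin--Lions lemma and a diagonal argument, along a subsequence and for every $T$, $u_n$ and $J_nu_n$ converge to some $u$ in $L^3L^3$ and weakly in $L^2H^1$, while $\sigma_n\rightharpoonup\bar\sigma$. Then $X_n$ converges in measure to the flow $X$ of $u$. Put $\sigma:=\sigma[u]$. Passing to a further subsequence, let $\xi$ and $\zeta$ be the weak limits in $L^{4/3}L^{4/3}$ of $|\sigma_n-\sigma|^{3/2}$ and $|\nabla J_nu_n-\nabla u|^{3/2}$, respectively.

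\textit{Step 2: We have $\zeta\le C\xi$ almost everywhere.}
All norms in this step are those of $L^{3/2}L^{3/2}$. By Duhamel's formula, $\nabla(u_n-u)-\cT(\sigma_n-\bar\sigma)\to0$. Let $\chi\ge0$ be smooth. The commutator $\chi\cT-\cT\chi$ is compact, because its kernel is dominated by that of $I$ and so it is a norm limit of operators with bounded kernels. Also $\chi J_n-J_n\chi\to0$ in operator norm. Hence
\[
\limsup\norm{\chi(\nabla J_nu_n-\nabla u)}\le C\limsup\norm{\chi(\sigma_n-\bar\sigma)}\le2C\lim\norm{\chi(\sigma_n-\sigma)}\,,
\]
where the last inequality uses $\norm{\chi(\bar\sigma-\sigma)}\le\lim\norm{\chi(\sigma_n-\sigma)}$. This says that $\iint\chi^{3/2}\zeta\le C\iint\chi^{3/2}\xi$, with $C$ independent of $\chi$.

\textit{Step 3: We have $\xi=0$.}
Write $f^{\sharp n}(a,t):=f(X_n(t,a),t)$. Since the flows preserve measure and converge in measure, $f^{\sharp n}\to f^\sharp$ in $L^qL^q$ for each $f\in L^qL^q$, $q<\infty$. By duality, $f_n\rightharpoonup f$ in $L^{4/3}L^{4/3}$ implies $f_n^{\sharp n}\rightharpoonup f^\sharp$. On the set of labels with $\int_0^T|(\nabla u)^\sharp|\,ds\le N$, \eqref{eq:onesided} gives
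\[
|\sigma_n^{\sharp n}-\sigma^\sharp|^{3/2}(a,t)\le C_N\int_0^t|(\nabla J_nu_n)^{\sharp n}-(\nabla u)^\sharp|^{3/2}(a,s)\,ds\,.
\]
Replacing $\sigma^\sharp$ and $(\nabla u)^\sharp$ by $\sigma^{\sharp n}$ and $(\nabla u)^{\sharp n}$ causes errors which vanish in $L^1L^1$. In the weak limit we get $\xi^\sharp\le C_N\int_0^t\zeta^\sharp\le CC_N\int_0^t\xi^\sharp$ for almost all of these labels. Gr\"onwall's lemma and the limit $N\to\infty$ give $\xi=0$.

\textit{Step 4: Conclusion.}
By Step 3 and the bound in $L^\infty L^3$, $\sigma_n\to\sigma$ in $L^2L^2$. The pressures then converge in $L^{3/2}L^{3/2}$. We can therefore pass to the limit in \eqref{eq:approx} and, using the lower semicontinuity of the dissipation, in the local energy equality. The limit $(u,\sigma)$ satisfies Definition \ref{def:sws}.
\end{proof}

\end{document}
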